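\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\aid}{\mathfrak{a}}
\newcommand{\did}{\mathfrak{d}}
\newcommand{\pid}{\mathfrak{p}}
\newcommand{\Diff}{\mathfrak{D}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}

\DeclareMathOperator{\dnm}{dnm}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[The zero-one law for arbitrary targets]{The exact range of the zero-one law for arbitrary targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

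\begin{abstract}
By theorems of Cassels and Gallagher, the set of numbers which can be approximated by rationals at a given rate is either null or full, whatever the rate.

We determine how far this remains true when the intervals around the rationals are replaced by arbitrary sets. If each $E_q$ is a union of at most polynomially many intervals, then the set of $x$ with $qx \in E_q \bmod 1$ for infinitely many $q$ has measure $0$ or $1$. If any faster growth is allowed for the number of intervals, then every measurable set arises in this way, up to a null set.

The same threshold is proved for reduced fractions and for series of non-negative functions, in every dimension and over every number field.
\end{abstract}

\maketitle

Most divergence theorems in metric Diophantine approximation are proved by showing that a limsup set has positive measure and then appealing to a zero-one law. The two classical laws date from 1950 (\cite{Cassels}) and 1961 (\cite{Gallagher}):

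\begin{theorem*}[Cassels; Gallagher]
For any $\psi : \N \to \R_{\geq 0}$, the set of $x \in [0,1]$ such that $|qx - a| < \psi(q)$ has a solution $a \in \Z$ for infinitely many $q \in \N$ has Lebesgue measure $0$ or $1$. The same holds if we also require that $(a,q) = 1$.
\end{theorem*}

Here $qx$ is asked to hit an interval centred at the origin, and both proofs depend on this. Multiplication by an integer sends such an interval to a concentric one, and enlarging intervals by a constant factor does not change the measure of a limsup set. This yields an invariant set, to which ergodicity applies. For targets of any other position or shape there is no invariant set in sight, which leaves the following problem.

\begin{question*}
How complicated can the sets $E_q \subseteq \R/\Z$ be, if the set
\begin{equation}\label{eq:general}
\{ x \in \R/\Z : qx \in E_q \hbox{ for infinitely many } q \in \N \}
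\end{equation}
is always to have measure $0$ or $1$?
\end{question*}

We answer this question. The law holds for all targets whose complexity is polynomial in $q$, and beyond that point there is no restriction at all on the set \eqref{eq:general}.

In \S\ref{sec:setup}, we review earlier work and state the main result (Theorem \ref{thm:main}). In \S\ref{sec:overlap}, we prove an overlap estimate for functions averaged over torsion points (Lemma \ref{lem:overlap}), and in \S\ref{sec:zeroone} we deduce the zero-one law (Theorem \ref{thm:zeroone}). In \S\ref{sec:unions}, we construct periodic sets whose union is close to a prescribed set (Lemma \ref{lem:stage}). The two halves are put together in \S\ref{sec:mainproof}.

\emph{Notation.} We write $|\cdot|$ for the maximum norm on $\R^D$, $\|\cdot\|$ for the distance to the nearest integer, and $\one_B$ for the indicator function of a set $B$. A \emph{box} is a product of intervals, with or without their endpoints.

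\tableofcontents

\section{Setup and main result}
\label{sec:setup}

We first recall what is known in each direction, and then give the general form of the problem and its solution.

\subsection{Existing results}
The laws of Cassels and Gallagher were extended to systems of linear forms by Beresnevich and Velani (\cite{BV}), to multiplicative approximation by Beresnevich, Haynes and Velani (\cite{BHaV}), and to number fields by Palmer (Theorem 2.1 in \cite{Palmer}). All of these results concern targets of a special shape, centred at the origin.

For intervals with a shifted centre, Ram\'irez (\cite{Ramirez}) obtained partial zero-one laws, and Beresnevich, Hauke and Velani (\cite{BHV}) showed how to reach full measure when quasi-independence is available. Full measure is also known for a fixed shift under the Duffin--Schaeffer divergence condition (\cite{OpenAI}). Shifts which vary with $q$ were studied by Hauke and Ram\'irez (\cite{HR}).

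In the negative direction, the closest result that we know of is the solution by Buczolich and Mauldin of a problem of Haight and von Weizs\"acker (see also \cite{BKM}):

\begin{theorem}[\cite{BM}]
There are a measurable function $f : (0,\infty) \to [0,\infty)$ and two intervals $I, J \subset (0,\infty)$ such that $\sum_{q \geq 1} f(qx)$ converges almost everywhere on $I$ and diverges almost everywhere on $J$.
\end{theorem}

This does not decide our question, because $f$ is not periodic. In \eqref{eq:general}, the condition with index $q$ has period $1/q$, so for large $q$ it cannot by itself tell one interval from another.

\subsection{Approximation with arbitrary targets}
Let $K$ be a number field of degree $n$ with ring of integers $\OK$, and let $m \in \N$. By an \emph{ideal} we mean a non-zero ideal of $\OK$, and we write $\Nm\aid$ for the norm of an ideal $\aid$. Put
\[
X = (K \otimes_{\Q} \R)^m / \OK^m ,
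\]
and let $\lambda$ be the Haar probability measure on $X$. We fix a $\Z$-basis of $\OK^m$, and so identify $X$ with $\R^D/\Z^D$, where $D = mn$. Implied constants may depend on $K$, $m$ and this basis. The classical case $X = \R/\Z$ is given by $K = \Q$ and $m=1$.

For an ideal $\aid$, let
\[
X[\aid] = \{ x \in X : \aid x = 0 \} \cong (\OK/\aid)^m .
\]
As in \cite{Palmer}, we take denominators to be ideals: for $\gamma \in K^m/\OK^m$, we put $\dnm \gamma = \{ a \in \OK : a\gamma = 0 \}$. The set of reduced fractions with denominator $\n$ is then
\[
F_{\n} = \{ \gamma \in X[\n] : \dnm \gamma = \n \}, \qquad 1 \leq \# F_{\n} \leq (\Nm\n)^m .
\]

A \emph{system of targets} is a family $g = (g_{\n})$ of measurable functions $g_{\n} : X \to [0,1]$, indexed by the ideals. We define
\begin{equation}\label{eq:def}
f_{\n}(x) = \sum_{\gamma \in F_{\n}} g_{\n}(x - \gamma), \qquad
\cA(g) = \Big\{ x \in X : \sum_{\n} f_{\n}(x) = \infty \Big\}.
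\end{equation}
If $g_{\n} = \one_{B_{\n}}$, then $\cA(g)$ is the set of $x$ such that $x - \gamma \in B_{\dnm \gamma}$ for infinitely many $\gamma$. If moreover each $B_{\n}$ is invariant under translation by $X[\n]$, then $\cA(g) = \limsup B_{\n}$. So our definition covers approximation both with and without a coprimality condition.

We measure the complexity of a function $u$ on $X$ by its \emph{variation}
\[
V(u) = \sup_{t \in \R^D \setminus \{0\}} \frac{1}{|t|} \int_X |u(x+t) - u(x)| \, d\lambda(x).
\]
This is a translation-invariant seminorm. The following properties are immediate, for $u,u' : X \to [0,1]$, $f : X \to \R_{\geq 0}$ and $h \in \Z \setminus \{0\}$:
\begin{equation}\label{eq:Vrules}
V(uu') \leq V(u) + V(u'), \quad V(\min(1,f)) \leq V(f), \quad V(u(h\,\cdot)) \leq |h| V(u).
\end{equation}
The indicator function of a box has variation at most $2D$. On $\R/\Z$, the variation of the indicator function of a finite union of intervals is its number of jumps.

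Given a function $M : [1,\infty) \to [1,\infty)$, we call $g$ \emph{$M$-regular} if $V(g_{\n}) \leq M(\Nm\n)$ for all $\n$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $M : [1,\infty) \to [1,\infty)$ be non-decreasing, and consider the condition
\begin{equation}\label{eq:poly}
\limsup_{t \to \infty} \frac{\log M(t)}{\log t} < \infty .
\end{equation}
\begin{enumerate}
\item[(i)] If \eqref{eq:poly} holds, then $\lambda(\cA(g)) \in \{0,1\}$ for every $M$-regular system $g$.
\item[(ii)] If \eqref{eq:poly} fails, then for every measurable set $S \subseteq X$ there is an $M$-regular system $g$ with $\lambda(\cA(g) \triangle S) = 0$. We can take $g_{\n} = \one_{B_{\n}}$, where $B_{\n}$ is an $X[\n]$-invariant finite union of boxes and $\lambda(B_{\n}) \to 0$ as $\Nm\n \to \infty$.
\end{enumerate}
\end{theorem}

In particular, we have the answer to our question:

\begin{corollary}\label{cor:circle}
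Let $M : [1,\infty) \to [1,\infty)$ be non-decreasing, and consider all sequences $(E_q)$ in which $E_q \subseteq \R/\Z$ is a union of at most $M(q)$ intervals. If \eqref{eq:poly} holds, then the set \eqref{eq:general} always has measure $0$ or $1$. Otherwise, every measurable subset of $\R/\Z$ agrees almost everywhere with such a set.
\end{corollary}

\textbf{Note.} Part (i) assumes no relation between the targets for different $\n$. For example, it applies to intervals with arbitrary centres and lengths, with or without coprimality. After truncating the terms at $1$, it also shows that a series $\sum_q c_q \|qx - y_q\|^{-s}$, with $s>0$ and arbitrary $c_q \geq 0$ and $y_q \in \R$, converges almost everywhere or diverges almost everywhere. The theorem does not say which of the two alternatives occurs.

\section{Overlap estimates}
\label{sec:overlap}

The functions $f_{\n}$ can overlap very heavily, and for arbitrary targets we cannot hope to estimate their correlations. Instead, we will cut them down to pieces whose sum is at most $1$, and then spread each piece out by averaging it over torsion points. In this section we show that the averaging creates only a bounded amount of new overlap.

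For $u \in L^2(X)$, let $\widehat{u}(\xi)$, $\xi \in \Z^D$, be its Fourier coefficients. For an ideal $\did$, we write $\did \mid \xi$ if the character $x \mapsto e^{2\pi i \xi \cdot x}$ is trivial on $X[\did]$. The operator
\[
P_{\did} u(x) = \frac{1}{\# X[\did]} \sum_{t \in X[\did]} u(x+t)
\]
keeps the Fourier coefficients with $\did \mid \xi$ and removes the others.

Let $\Lambda(\did) = \log \Nm\pid$ if $\did = \pid^j$ for a prime ideal $\pid$ and some $j \geq 1$, and let $\Lambda(\did) = 0$ otherwise. Then
\begin{equation}\label{eq:chebyshev}
\sum_{\did \mid \n} \Lambda(\did) = \log \Nm\n .
\end{equation}
For $\Nm\n \geq 2$, we define
\[
T_{\n} = \frac{1}{\log \Nm\n} \sum_{\did \mid \n} \Lambda(\did) P_{\did}.
\]
By \eqref{eq:chebyshev}, this is an average of translations. So it preserves positivity and integrals, and it is a contraction on $L^2(X)$. Moreover,
\begin{equation}\label{eq:multiplier}
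\widehat{T_{\n} u}(\xi) = \frac{\widehat{u}(\xi)}{\log \Nm\n} \sum_{\did \mid \n, \ \did \mid \xi} \Lambda(\did).
\end{equation}
Choosing a divisor at random according to \eqref{eq:chebyshev} is a standard device in multiplicative number theory; see \cite{Chains} for a recent application to primitive sets.

The goal of this section is the following lemma.

\begin{lemma}\label{lem:overlap}
Let $C \geq 1$, and let $w_{\n} : X \to [0,1]$ be measurable functions, indexed by finitely many ideals of norm at least $2$. Suppose that
\[
\sum_{\n} w_{\n} \leq 1 \quad \hbox{and} \quad V(w_{\n}) \leq (\Nm\n)^C \ \hbox{ for all } \n .
\]
Then we have
\[
\Big\| \sum_{\n} T_{\n} w_{\n} \Big\|_2 \ll \sqrt{C}.
\]
\end{lemma}

We need two preliminary facts. A small frequency has few divisors, and a function of small variation is concentrated on small frequencies.

\begin{lemma}\label{lem:divisors}
There is a constant $c_0$, depending only on $K$, $m$ and the chosen basis, such that for all $\xi \in \Z^D \setminus \{0\}$ we have
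\[
\sum_{\did \mid \xi} \Lambda(\did) \leq c_0 \log (2|\xi|).
\]
\end{lemma}

\begin{proof}
Let $\Diff$ be the different of $K$. By duality for the trace form, there is a $\Z$-linear isomorphism $\xi \mapsto (y_1,\ldots,y_m)$ from $\Z^D$ to $(\Diff^{-1})^m$ such that $\xi \cdot x = \sum_i \Tr(y_i x_i)$ for all $x \in (K \otimes_{\Q} \R)^m$. Choose $i$ with $y_i \neq 0$.

If $\did \mid \xi$, then $\Tr(y_i \did^{-1}) \subseteq \Z$, and so $y_i \did^{-1} \subseteq \Diff^{-1}$. In other words, $\did$ divides the ideal $y_i \Diff$. This ideal has norm $\ll |\xi|^n$, and the result follows from \eqref{eq:chebyshev}.
\end{proof}

\begin{lemma}\label{lem:tail}
For any measurable $w : X \to [0,1]$ and any $R > 0$, we have
\[
\sum_{|\xi| > R} |\widehat{w}(\xi)|^2 \leq \frac{D \, V(w)}{R}.
\]
\end{lemma}

\begin{proof}
Let $e_1,\ldots,e_D$ be the standard basis of $\R^D$. For $0 < s \leq 1/R$, Parseval's identity and the bounds $0 \leq w \leq 1$ give
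\[
\sum_{\xi} (2 - 2\cos 2\pi s \xi_i) \, |\widehat{w}(\xi)|^2
= \int_X |w(x + se_i) - w(x)|^2 \, d\lambda(x) \leq \frac{V(w)}{R}.
\]
If $|\xi_i| > R$, then the mean of $2 - 2\cos 2\pi s\xi_i$ over $0 < s \leq 1/R$ is at least $2 - 1/\pi > 1$. We now average over $s$ and sum over $i$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:overlap}]
We partition $\Z^D \setminus \{0\}$ into the sets
\[
Z_j = \{ \xi \neq 0 : 2^j \leq \log_2 (2|\xi|) < 2^{j+1} \}, \qquad j \geq 0 .
\]
Put $L = 2(C+5)$ and
\[
J(\n) = \{ j \geq 0 : 2^j \leq L \log \Nm\n \}.
\]
Write $w_{\n} = \widehat{w}_{\n}(0) + a_{\n} + b_{\n}$, where $a_{\n}$ is the part of the Fourier series of $w_{\n}$ with frequencies in $\bigcup_{j \in J(\n)} Z_j$. We treat the three parts separately.

The constants $\widehat{w}_{\n}(0)$ are non-negative and fixed by $T_{\n}$, and their sum is at most $1$.

Next, if $\xi \in Z_j$ and $|\xi| \leq (\Nm\n)^{C+4}$, then $2^j \leq (C+5) \log_2 \Nm\n$, and so $j \in J(\n)$. Hence all frequencies of $b_{\n}$ satisfy $|\xi| > (\Nm\n)^{C+4}$, and Lemma \ref{lem:tail} gives $\|b_{\n}\|_2 \leq \sqrt{D} (\Nm\n)^{-2}$. Therefore
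\[
\Big\| \sum_{\n} T_{\n} b_{\n} \Big\|_2 \leq \sqrt{D} \sum_{\n} (\Nm\n)^{-2} \ll 1 .
\]

It remains to bound $G = \sum_{\n} T_{\n} a_{\n}$. Define
\[
u_{\did,j} = \sum_{\n \, : \, \did \mid \n, \ j \in J(\n)} \frac{w_{\n}}{\log \Nm\n}.
\]
By \eqref{eq:multiplier}, for $\xi \in Z_j$ we have
\[
\widehat{G}(\xi) = \sum_{\did \mid \xi} \Lambda(\did) \, \widehat{u}_{\did,j}(\xi).
\]
The Cauchy--Schwarz inequality and Lemma \ref{lem:divisors} then give
\[
|\widehat{G}(\xi)|^2 \leq c_0 2^{j+1} \sum_{\did} \Lambda(\did) \, |\widehat{u}_{\did,j}(\xi)|^2 .
\]
Summing over $\xi \in Z_j$ and then over $j$, we obtain
\begin{equation}\label{eq:Gbound}
\|G\|_2^2 \leq c_0 \sum_{j \geq 0} 2^{j+1} \sum_{\did} \Lambda(\did) \, \|u_{\did,j}\|_2^2 .
\end{equation}
Since $\sum_{\n} w_{\n} \leq 1$, another application of Cauchy--Schwarz gives the pointwise bound
\[
u_{\did,j}^2 \leq \sum_{\n \, : \, \did \mid \n, \ j \in J(\n)} \frac{w_{\n}}{(\log \Nm\n)^2}.
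\]
We insert this into \eqref{eq:Gbound} and sum over $\did$ using \eqref{eq:chebyshev}. This yields
\[
\|G\|_2^2 \leq c_0 \sum_{\n} \frac{\widehat{w}_{\n}(0)}{\log \Nm\n} \sum_{j \in J(\n)} 2^{j+1}
\leq 4 c_0 L \sum_{\n} \widehat{w}_{\n}(0) \leq 4 c_0 L ,
\]
and the lemma follows.
\end{proof}

\section{A zero-one law}
\label{sec:zeroone}

In this section we prove the positive half of our main result.

\begin{theorem}\label{thm:zeroone}
Let $g$ be a system of targets, and suppose that for some $C \geq 1$ we have $V(g_{\n}) \leq (\Nm\n)^C$ for all but finitely many $\n$. Then $\cA(g)$ has measure $0$ or $1$.
\end{theorem}

As we only use reduced fractions, the function $f_{\n}$ in \eqref{eq:def} need not be fixed by $T_{\n}$. The next lemma shows that the resulting loss is small.

\begin{lemma}\label{lem:leak}
Let $\Nm\n \geq 2$, and let $w$ be a measurable function with $0 \leq w \leq f_{\n}$. Then for every measurable $Y \subseteq X$ we have
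\[
\int_Y T_{\n} w \, d\lambda \leq \int_Y f_{\n} \, d\lambda + \varepsilon(\n) \int_X w \, d\lambda,
\quad \hbox{where} \quad
\varepsilon(\n) = \frac{1}{\log \Nm\n} \sum_{\pid \mid \n} \frac{\log \Nm\pid}{\Nm\pid}.
\]
Moreover, $\varepsilon(\n) \to 0$ as $\Nm\n \to \infty$.
\end{lemma}

\begin{proof}
For $\gamma \in F_{\n}$, put $w_{\gamma}(x) = w(x) g_{\n}(x-\gamma)/f_{\n}(x)$, with $w_{\gamma}(x) = 0$ if $f_{\n}(x) = 0$. Then $w = \sum_{\gamma} w_{\gamma}$ and $0 \leq w_{\gamma}(x) \leq g_{\n}(x - \gamma)$. For a prime power $\did = \pid^j$ dividing $\n$, we have
\[
P_{\did} w(x) = \frac{1}{\# X[\did]} \sum_{t \in X[\did]} \sum_{\gamma \in F_{\n}} w_{\gamma}(x+t),
\qquad w_{\gamma}(x+t) \leq g_{\n}(x - (\gamma - t)).
\]
For each fixed $t$, the terms of the inner sum with $\gamma - t \in F_{\n}$ add up to at most $f_{\n}(x)$.

To deal with the other terms, let $\pid^v$ be the exact power of $\pid$ dividing $\n$. The group $X[\n]$ is the direct sum of its primary components, and subtracting $t$ from $\gamma \in F_{\n}$ changes only the component in $X[\pid^v]$. We have $\gamma - t \notin F_{\n}$ exactly when the new component lies in $X[\pid^{v-1}]$. This never happens if $j < v$, and it happens for a proportion $(\Nm\pid)^{-m}$ of the $t$ if $j = v$.

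So the other terms contribute nothing if $j<v$, and they contribute a function of integral at most $(\Nm\pid)^{-1} \int_X w \, d\lambda$ if $j = v$. Averaging over $\did$ with the weights $\Lambda(\did)/\log \Nm\n$ gives the inequality.

Finally, for any $y \geq 1$ we have
\[
\varepsilon(\n) \leq \frac{1}{\log \Nm\n} \sum_{\Nm\pid \leq y} \log \Nm\pid + \frac{1}{y},
\]
which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeroone}]
Suppose that $\delta = \lambda(\cA(g))$ satisfies $0 < \delta < 1$. We will construct functions which are bounded in $L^2$ and asymptotically equidistributed, and show that they cannot avoid the complement of $\cA(g)$. (The use of equidistribution in place of ergodicity is in the spirit of \cite{BHV}.)

By Egorov's theorem, there is a set $Y$ with $\lambda(Y) > 0$ on which $\sum_{\n} f_{\n}$ converges uniformly. Thus
\begin{equation}\label{eq:egorov}
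\sum_{\Nm\n \geq Q} \int_Y f_{\n} \, d\lambda \to 0 \quad \hbox{as } Q \to \infty .
\end{equation}

Let $Q$ be large, and list the ideals of norm at least $Q$ as $\n_1, \n_2, \ldots$, in order of non-decreasing norm. Put
\[
s_0 = 0, \qquad s_i = \min(1, f_{\n_1} + \cdots + f_{\n_i}).
\]
We have $s_i \to 1$ on $\cA(g)$, so we can choose $r$ such that $\mu_Q := \int_X s_r \, d\lambda \geq \delta/2$. For $1 \leq i \leq r$, let $w_{\n_i} = s_i - s_{i-1}$. Then
\[
0 \leq w_{\n_i} \leq f_{\n_i} \quad \hbox{and} \quad \sum_{i=1}^r w_{\n_i} = s_r \leq 1 .
\]
There are $O(t)$ ideals of norm at most $t$. So if $Q$ is large enough, then \eqref{eq:Vrules} gives
\[
V(w_{\n_i}) \leq 2 \sum_{l \leq i} V(f_{\n_l}) \leq 2 \sum_{l \leq i} (\Nm\n_l)^{m+C} \leq (\Nm\n_i)^{m+C+2}.
\]

Now define
\[
\Phi_Q = \sum_{i=1}^r T_{\n_i} w_{\n_i}.
\]
By Lemma \ref{lem:overlap}, the norms $\|\Phi_Q\|_2$ are bounded independently of $Q$. We have $\widehat{\Phi}_Q(0) = \mu_Q$, while for fixed $\xi \neq 0$ it follows from \eqref{eq:multiplier} and Lemma \ref{lem:divisors} that
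\[
|\widehat{\Phi}_Q(\xi)| \leq \frac{c_0 \log(2|\xi|)}{\log Q} \sum_{i=1}^r \int_X w_{\n_i} \, d\lambda
\leq \frac{c_0 \log(2|\xi|)}{\log Q} \to 0 .
\]
Hence $\Phi_Q - \mu_Q \to 0$ weakly in $L^2(X)$, and so
\[
\liminf_{Q \to \infty} \int_Y \Phi_Q \, d\lambda \geq \frac{\delta \lambda(Y)}{2} > 0 .
\]
On the other hand, Lemma \ref{lem:leak} and \eqref{eq:egorov} give
\[
\int_Y \Phi_Q \, d\lambda \leq \sum_{\Nm\n \geq Q} \int_Y f_{\n} \, d\lambda + \sup_{\Nm\n \geq Q} \varepsilon(\n) \to 0 .
\]
This is a contradiction.
\end{proof}

\section{Unions of periodic sets}
\label{sec:unions}

We now turn to the negative half. For $q \in \N$, we call a subset of $X = \R^D/\Z^D$ \emph{$q$-periodic} if it is invariant under translation by $X[q\OK] = (q^{-1}\Z/\Z)^D$. Such a set is evenly spread over $X$ when $q$ is large. We will show that a union of such sets need not be.

\begin{lemma}\label{lem:stage}
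Suppose that $M$ is non-decreasing and that \eqref{eq:poly} fails. Let $R \subseteq X$ be a finite union of boxes, and let $0 < \varepsilon < 1$ and $Q_0 \geq 1$. Then there are a finite set $\mathcal{P}$ of rational primes greater than $Q_0$ and, for each $q \in \mathcal{P}$, a $q$-periodic finite union of boxes $B_q$, such that
\[
V(\one_{B_q}) \leq M(q), \qquad \lambda(B_q) \leq 2\varepsilon, \qquad
\lambda \Big( R \,\triangle \bigcup_{q \in \mathcal{P}} B_q \Big) \leq 4\varepsilon .
\]
\end{lemma}

We first build a model on $X^k$, in which the $i$th set does not depend on the $i$th coordinate. It resembles the strategies for hat-guessing games with many colours (\cite{LS}), where each player sees every hat but their own and the wrong guesses are made to coincide. Treating translations of coprime orders as independent directions goes back to Rudin's work on Riemann sums (\cite{Rudin}).

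Fix a finite union of boxes $R$, an integer $k \geq 3$ and a cube $I = [0,\eta)^D$ whose measure $\theta = \eta^D$ satisfies $0 < \theta \leq 1/4$. Put $\beta = (1-\theta)^{k-1}$, and define
\[
H_i = \Big\{ z \in X^k : z_j \notin I \hbox{ for all } j \neq i, \ \ \sum_{j \neq i} z_j \in R \Big\},
\qquad H = \bigcup_{i=1}^k H_i .
\]
Each $H_i$ has measure at most $\beta$. For $x \in X$, let $\rho(x)$ be the probability that $z \in H$, when $z$ is chosen uniformly subject to $z_1 + \cdots + z_k = x$. Under this distribution, any $k-1$ of the coordinates are independent and uniform on $X$.

\begin{lemma}\label{lem:model}
If $(x - I) \cap R = \emptyset$, then $\rho(x) \leq \beta$. If $x - I \subseteq R$, then $\rho(x) \geq k\theta\beta/2$.
\end{lemma}

\begin{proof}
Suppose that $(x-I) \cap R = \emptyset$ and $z \in H_i$. Then $x - z_i \in R$, and so $z_i \notin I$. Thus a point of $H$ with sum $x$ has no coordinate in $I$, and this has probability at most $\beta$.

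Now suppose that $x - I \subseteq R$. If $z_i$ is the only coordinate in $I$, then $z \in H_i$. These $k$ events are disjoint and equally likely, so it is enough to consider $i = 1$. The probability that $z_1 \in I$ and $z_2,\ldots,z_{k-1} \notin I$ is $\theta(1-\theta)^{k-2} \geq \theta\beta$. Given this event and the values of $z_1, z_3, \ldots, z_{k-1}$, the coordinate $z_2$ is uniform on $X \setminus I$. So $z_k = x - z_1 - \cdots - z_{k-1}$ lies in $I$ with conditional probability at most $\theta/(1-\theta) \leq 1/2$, and the result follows.
\end{proof}

The ratio of these two bounds is $k\theta/2$, which we can make as large as we like. Next we transfer the model to $X$, at a cost which is polynomial for each fixed $k$.

\begin{lemma}\label{lem:transfer}
For each sufficiently large $Q$, there are distinct primes $q_1,\ldots,q_k$ in $[Q,2Q]$ and finite unions of boxes $B_1,\ldots,B_k \subseteq X$ such that $B_i$ is $q_i$-periodic and
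\[
V(\one_{B_i}) \leq Q^{2k^2+1}, \qquad \lambda(B_i) \leq 2\beta .
\]
They can be chosen so that $U(Q) = B_1 \cup \cdots \cup B_k$ satisfies
\begin{equation}\label{eq:weak}
\lim_{Q \to \infty} \int_X \phi \, \one_{U(Q)} \, d\lambda = \int_X \phi \rho \, d\lambda
\quad \hbox{for every } \phi \in L^1(X).
\end{equation}
\end{lemma}

\begin{proof}
Choose any $k$ distinct primes in $[Q,2Q]$, and let $P$ be their product. For $i < k$, the Chinese remainder theorem gives an integer $h_i \in [P^{2i}, P^{2i} + P)$ with
\[
h_i \equiv 1 \bmod q_i, \qquad h_i \equiv 0 \bmod q_j \quad (1 \leq j \leq k, \ j \neq i).
\]
Put $h_k = 1 - h_1 - \cdots - h_{k-1}$. Then for all $1 \leq i,j \leq k$ we have
\[
h_1 + \cdots + h_k = 1, \qquad q_i \mid h_j \ \hbox{ if } i \neq j, \qquad h_j \notin \{0,1\}, \qquad |h_j| \ll_k Q^{2k^2}.
\]

Define $\pi : X \to X^k$ by $\pi(x) = (h_1 x, \ldots, h_k x)$, and let $B_i = \pi^{-1}(H_i)$. Explicitly,
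\[
\one_{B_i}(x) = \one_R((1-h_i)x) \prod_{j \neq i} \one_{X \setminus I}(h_j x).
\]
Every multiplier in this formula is a non-zero multiple of $q_i$, so $B_i$ is a $q_i$-periodic finite union of boxes. By \eqref{eq:Vrules} we have $V(\one_{B_i}) \ll_{k,R} Q^{2k^2}$, which gives the bound on the variation for large $Q$.

We claim that the measures $\pi_*\lambda$ converge weakly to Haar measure on $X^k$ as $Q \to \infty$. The Fourier coefficient of $\pi_* \lambda$ at a fixed non-zero $(\xi_1,\ldots,\xi_k) \in (\Z^D)^k$ vanishes unless the vector
\[
\sum_{j=1}^k h_j \xi_j = \xi_k + \sum_{j<k} h_j (\xi_j - \xi_k)
\]
is zero. If all the $\xi_j$ are equal, then this vector is $\xi_k \neq 0$. Otherwise, for large $Q$, the last term with $\xi_j \neq \xi_k$ is larger than all the others put together. This proves the claim.

The sets $H_i$ and $H$ have boundaries of measure zero. Hence $\lambda(B_i)$ tends to the measure of $H_i$, and so is at most $2\beta$ for large $Q$. Also, the coordinates of $\pi(x)$ sum to $x$, so for continuous $\phi$ we have
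\[
\int_X \phi \, \one_{U(Q)} \, d\lambda
= \int_H \phi(z_1 + \cdots + z_k) \, d\pi_*\lambda(z)
\to \int_H \phi(z_1 + \cdots + z_k) \, dz = \int_X \phi\rho \, d\lambda .
\]
Since $\one_{U(Q)}$ and $\rho$ are bounded by $1$, this extends to all $\phi \in L^1(X)$.
\end{proof}

The set $U(Q)$ is small, but it is far denser inside $R$ than outside. Taking a suitable number of such sets now fills most of $R$ and little else.

\begin{proof}[Proof of Lemma \ref{lem:stage}]
Choose $\eta$ so small that $\theta \leq 1/4$ and that the set
\[
E = \{ x \in X : x - I \hbox{ meets both } R \hbox{ and } X \setminus R \}
\]
has measure at most $\varepsilon$. Then choose $k \geq 3$ so large that
\[
\beta \leq \varepsilon \quad \hbox{and} \quad e^{-k\theta\varepsilon/2} \leq \varepsilon ,
\]
and put $r = \lceil \varepsilon/\beta \rceil$, so that $\varepsilon \leq r\beta \leq 2\varepsilon$.

Let $x \notin E$, and note that $x \in x - I$. If $x \in R$, then Lemma \ref{lem:model} gives $(1-\rho(x))^r \leq e^{-rk\theta\beta/2} \leq \varepsilon$. If $x \notin R$, then it gives $(1-\rho(x))^r \geq 1 - r\beta \geq 1 - 2\varepsilon$. Hence
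\[
\| (1-\rho)^r - \one_{X \setminus R} \|_1 \leq 3\varepsilon .
\]
Put $\phi = \one_R - \one_{X \setminus R}$. For any measurable $u : X \to [0,1]$, we have
\begin{equation}\label{eq:linear}
\| u - \one_{X \setminus R} \|_1 = \lambda(X \setminus R) + \int_X \phi u \, d\lambda .
\end{equation}

We now replace the $r$ factors $1 - \rho$ one at a time. Suppose that $1 \leq l \leq r$, and that $Q_1,\ldots,Q_{l-1}$ have been chosen. Let
\[
\phi_l = \phi \, (1-\rho)^{r-l} \prod_{1 \leq j<l} \big(1 - \one_{U(Q_j)}\big).
\]
Since \eqref{eq:poly} fails, there are arbitrarily large $Q$ with $M(Q) \geq Q^{2k^2+1}$. By \eqref{eq:weak}, we can choose such a value $Q_l > 2Q_{l-1}$, large enough for Lemma \ref{lem:transfer} to apply, with
\[
\Big| \int_X \phi_l \, \big(\one_{U(Q_l)} - \rho\big) \, d\lambda \Big| \leq \frac{\varepsilon}{r}.
\]
Let $U = U(Q_1) \cup \cdots \cup U(Q_r)$. Adding these $r$ inequalities, we find that
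\[
\Big| \int_X \phi \, \one_{X \setminus U} \, d\lambda - \int_X \phi \, (1-\rho)^r \, d\lambda \Big| \leq \varepsilon .
\]
By \eqref{eq:linear}, it follows that $\lambda(R \triangle U) \leq 4\varepsilon$.

Let $\mathcal{P}$ consist of the $kr$ primes used in the sets $U(Q_l)$. They are distinct and greater than $Q_0$. If $q \in \mathcal{P}$ lies in $[Q_l, 2Q_l]$, then the corresponding set $B_q$ satisfies
\[
V(\one_{B_q}) \leq Q_l^{2k^2+1} \leq M(Q_l) \leq M(q)
\quad \hbox{and} \quad
\lambda(B_q) \leq 2\beta \leq 2\varepsilon ,
\]
as required.
\end{proof}

\section{Proving Theorem \ref{thm:main}}
\label{sec:mainproof}

It remains to combine Theorem \ref{thm:zeroone} and Lemma \ref{lem:stage}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If \eqref{eq:poly} holds, then there is some $C \geq 1$ with $M(t) \leq t^C$ for all large $t$. So part (i) follows from Theorem \ref{thm:zeroone}.

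Now suppose that \eqref{eq:poly} fails, and let $S \subseteq X$ be measurable. For each $s \in \N$, choose a finite union of boxes $R_s$ with $\lambda(R_s \triangle S) \leq 2^{-s}$. For $s = 1,2,\ldots$ in turn, apply Lemma \ref{lem:stage} to $R_s$, with $\varepsilon = 2^{-s}$ and with $Q_0$ larger than every prime used so far. We obtain pairwise disjoint finite sets of primes $\mathcal{P}_s$, and sets $B_q$, such that
\[
U_s = \bigcup_{q \in \mathcal{P}_s} B_q \quad \hbox{satisfies} \quad \lambda(U_s \triangle S) \leq 5 \cdot 2^{-s}.
\]
By the Borel--Cantelli lemma, for almost every $x$ we have $\one_{U_s}(x) = \one_S(x)$ for all large $s$. As each $\mathcal{P}_s$ is finite, the set $\limsup_q B_q = \limsup_s U_s$ therefore agrees with $S$ almost everywhere.

Put $B_{\n} = B_q$ if $\n = q\OK$ for some $q \in \bigcup_s \mathcal{P}_s$, and $B_{\n} = \emptyset$ otherwise, and let $g_{\n} = \one_{B_{\n}}$. Since $\Nm(q\OK) = q^n \geq q$ and $M$ is non-decreasing, the system $g$ is $M$-regular. We have $\lambda(B_q) \leq 2^{1-s}$ for $q \in \mathcal{P}_s$, so $\lambda(B_{\n}) \to 0$. Finally, each $B_{\n}$ is $X[\n]$-invariant, and so $\cA(g) = \limsup B_{\n}$. This proves part (ii).
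\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:circle}]
Take $K = \Q$ and $m = 1$. If $g_q(x) = \one_{E_q}(qx)$, then $\cA(g)$ is the set \eqref{eq:general}, and $V(g_q) \leq 2qM(q)$. So the first assertion follows from Theorem \ref{thm:main}(i), applied to the function $2tM(t)$.

For the second, take the sets $B_q$ given by Theorem \ref{thm:main}(ii). As $B_q$ is $q$-periodic, we have $B_q = \{ x : qx \in E_q \}$ for some finite union of intervals $E_q$. The function $\one_{E_q}$ has at most $V(\one_{B_q}) \leq M(q)$ jumps. So after adding or removing finitely many points, $E_q$ is a union of at most $M(q)$ intervals. These changes alter the set \eqref{eq:general} only by a countable set.
\end{proof}

\end{document}
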